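\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Parabolic Boundary Harnack Principle]{The Parabolic Boundary Harnack Principle in Dini and H\"older Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the parabolic Boundary Harnack Principle for divergence form equations above any Dini continuous space-time graph, and show that the Dini condition is sharp already for the heat equation. For non-divergence equations we prove it in $C^{\alpha,\beta}_{x',t}$ domains for all $\beta>0$ and all $\alpha\ge 1/2$, the endpoint included.
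\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of main results}
This paper determines how rough a time-dependent graph domain may be for the parabolic Boundary Harnack Inequality to hold. The setting is that of De Silva and Savin \cite{DS3}.

Let $n\ge2$, write $x=(x',x_n)$, and let $g(x',t)$ be continuous with $g(0,0)=0$. Put
$$H(x,t):=x_n-g(x',t),\qquad \Omega:=\{H>0\},\qquad \Gamma:=\{H=0\},$$
$$\mathcal C_r:=\{|x'|<r,\ |t|<r^2,\ 0<H<r\}.$$
Let $\overline E$ and $\underline E$ be the points with $x'=0$, $H=1/2$, and $t=1/2$, $t=-1/2$ respectively. The operator is $Lu=\dv(A\nabla u)$ or $Lu=\tr(AD^2u)$, where $A=A(x,t)$ is measurable and symmetric, and $\lambda I\le A\le\Lambda I$ with $\lambda>0$. Solutions and subsolutions of $u_t=Lu$ are continuous. They are weak in the first case, and of class $W^{2,1}_{n+1,loc}$ in the second.

A \emph{modulus} is a continuous, increasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. It is \emph{Dini} if $\int_0^1\omega(r)\,dr/r<\infty$.

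\begin{thm}[Dini domains]\label{T1}
Let $L$ be in divergence form, and assume that
\begin{equation}\label{mod}
|g(x',t)-g(y',s)|\le\omega(|x'-y'|+|t-s|)
\end{equation}
for a Dini modulus $\omega$. If $u,v$ are positive solutions in $\mathcal C_1$ and $u$ vanishes continuously on $\Gamma$, then
\begin{equation}\label{PBH}
\frac uv\le C\,\frac{u(\overline E)}{v(\underline E)}\quad\text{in }\mathcal C_{1/2},
\end{equation}
where $C=C(n,\lambda,\Lambda,\omega)$.
\end{thm}

In particular \eqref{PBH} holds if $g\in C^{\alpha,\beta}_{x',t}$ for any $\alpha,\beta>0$. In \cite{DS3} it was proved for $\alpha>1/2$, $\beta>1/3$, and for the heat equation also for $\alpha>0$, $\beta=1/2$. For non-divergence operators the restriction on $\beta$ disappears as well, and $\alpha=1/2$ is allowed.

\begin{thm}[$C^{\frac12,0+}$ domains]\label{T2}
There is $\alpha_0=\alpha_0(n,\lambda,\Lambda)<1/2$ with the following property. Let $L$ be in non-divergence form, and assume that
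$$|g(x',t)-g(y',s)|\le M|x'-y'|^\alpha+\omega(|t-s|)$$
with $\alpha_0\le\alpha\le1$ and $\omega$ a Dini modulus. Then \eqref{PBH} holds for $u,v$ as in Theorem \ref{T1}, with $C=C(n,\lambda,\Lambda,M,\alpha,\omega)$.
\end{thm}

For each $\alpha<1/2$, Bass and Burdzy \cite{BB3} gave a non-divergence operator and a time-independent $C^\alpha$ domain for which the principle fails. Hence the H\"older exponents for which \eqref{PBH} holds for all non-divergence operators, in all dimensions, are exactly $\alpha\ge1/2$, $\beta>0$. The hypothesis of Theorem \ref{T1} is also optimal.

\begin{thm}[Non-Dini domains]\label{T3}
Let $\omega$ be a modulus which is not Dini. There are a function $g$ satisfying \eqref{mod} and bounded positive solutions $u,v$ of the heat equation in $\mathcal C_1$, both vanishing continuously on $\Gamma$, such that $u/v$ is unbounded in $\mathcal C_{1/2}$.
\end{thm}

We do not determine the best $\alpha_0$ for given ellipticity constants. Also, Theorem \ref{T3} concerns the joint modulus, so it does not show that the Dini condition in time alone is necessary in Theorem \ref{T2}.

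\subsection{Known literature}
We mention only the work closest to ours, and refer to \cite{DS3,T} for the wider history.

\subsubsection{Elliptic case}
For divergence form operators the principle holds in all H\"older domains, by Bass and Burdzy \cite{BB1} and Ba\~nuelos, Bass and Burdzy \cite{BBB}. For the Laplacian, Aikawa went beyond the H\"older scale under integral conditions of Dini type \cite{A1}, and constructed a domain showing their sharpness \cite{A2}. Theorems \ref{T1} and \ref{T3} are parabolic counterparts of his results. Non-divergence operators were treated in \cite{BB3}, for $\alpha>1/2$, and for all $\alpha>0$ under an additional uniform regularity condition. Analytic proofs are in \cite{DS1,DS2}. To our knowledge the case $\alpha\le1/2$ of Theorem \ref{T2} is new even for elliptic equations.

\subsubsection{Parabolic case}
The Lipschitz theory goes back to Kemper \cite{K}; see \cite{FGS,FSY} for variable coefficients and \cite{T} for equations with a right-hand side. Cylinders over rough time-independent domains were studied in \cite{BB2}. For time-dependent H\"older graphs the best results we know are those of \cite{DS3} quoted above.

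Our iteration over boundary layers is a form of the box argument of \cite{BB1}, and of the iteration in \cite{DS1,DS3}. The use of vertical translations also appears in the proof for the heat equation in \cite{DS3}. The new ingredient is Lemma \ref{ML}. It compares a subsolution with a solution that is translated vertically by a \emph{time-dependent} amount, and it needs no regularity of $g$ in time. Its proof in divergence form uses negative powers of a solution as in Moser \cite{M}, and exponential weights as in Davies \cite{D}.

\subsection{Organization of the paper}
Section 2 states Lemma \ref{ML} and deduces from it the Carleson estimate and \eqref{PBH}. The lemma is proved by an energy estimate in Section 3 for divergence form operators, and by following the paths of a diffusion in Section 4 for non-divergence operators. Section 5 contains the counterexample.

\section{Reduction of Theorems \ref{T1} and \ref{T2} to a decay lemma}

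Constants are \emph{universal} if they depend only on the data listed in the two theorems. After enlarging $\omega$, we may assume in both cases that \eqref{mod} holds and that $\omega(r)\ge r$. For $X=(x,t)$ we write
$$Q_r(X):=B_r(x)\times(t-r^2,t],\qquad X+\sigma e_n:=(x+\sigma e_n,t).$$

\subsection{Harnack inequality}
We use the interior estimate in the following form.

\begin{thm}[\cite{M,KS}]\label{Har}
Let $u\ge0$ be a solution in $Q_r$ and let $\delta\in(0,1)$. If $(y,s),(x,t)\in Q_{(1-\delta)r}$ and $t-s\ge\delta r^2$, then $u(y,s)\le C(n,\lambda,\Lambda,\delta)\,u(x,t)$.
\end{thm}

\begin{lem}\label{chain}
Let $u$ be a positive solution in $\mathcal C_1$, and let $r>0$ be less than a small universal constant. If $X\in\mathcal C_{2/3}$ and $H(X)\ge2\omega(r)$, then
$$e^{-C_0/r}u(\underline E)\le u(X)\le e^{C_0/r}u(\overline E),$$
with $C_0$ universal.
\end{lem}

\begin{proof}
Let $\bar r=r/4$, and let $k\ge0$ be the least integer with $H(X)+k\bar r\ge1/2$, so that $k\le1/\bar r$. Put $(x_i,t_i)=(x+i\bar re_n,t\pm i\bar r^2)$ for $0\le i\le k$. On $B_{2\bar r}(x_i)\times(t_i-4\bar r^2,t_i+4\bar r^2)$ the function $g$ differs from $g(x',t)$ by at most $\omega(r)$, so these cylinders lie in $\mathcal C_1$. Apply Theorem \ref{Har} $k$ times. The last point satisfies $1/3\le H\le3/4$, $|x'|<2/3$ and $|t|<9/20$. It is therefore joined to $\overline E$ forward in time, and to $\underline E$ backward in time, by Harnack chains of universal length.
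\end{proof}

\subsection{The decay lemma}
Call $W$ \emph{admissible} in a cylinder if it is bounded, continuous and nonnegative there, vanishes outside $\Omega$, and is a subsolution in $\{W>0\}$.

\begin{lem}\label{ML}
Under the assumptions of either Theorem \ref{T1} or Theorem \ref{T2}, there are universal $C_*,K_*,\eps>0$ such that the following holds. Let $K\ge K_*$, $K^{-\eps}\le h\le1$ and $Q=Q_{C_*h}(X_0)$. Let $W$ be admissible in $Q$, and let $f$ be a positive solution in $\Omega\cap Q$. Assume that in $Q$ either
\begin{itemize}
\item[(a)] $f\le1$ on $\{W>0\}$ and $f\ge e^K$ on $\{H\ge h\}$, or
\item[(b)] $f\ge e^K$ on $\{W>0\}$ and $f\le1$ on $\{H\ge h\}$.
\end{itemize}
Then $W(X_0)\le e^{-K}\sup_QW$.
\end{lem}

We assume the lemma for the rest of this section. Normalize $u(\overline E)=v(\underline E)=1$, and set
$$K_j=2^j,\qquad h_j=2\omega(C_0/K_j)+K_j^{-\eps},\qquad \ell_j=6C_*h_j .$$
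The Dini condition gives $\sum\ell_j<\infty$. Fix a large universal $J$ with $\sum_{j\ge J}\ell_j\le1/15$. For $j\ge J$, Lemma \ref{chain} gives
\begin{equation}\label{int}
u\le e^{K_j},\qquad v\ge e^{-K_j}\qquad\text{in }\mathcal C_{2/3}\cap\{H\ge h_j\}.
\end{equation}
Let $1/2\le s\le2/3-\ell_j$. Suppose that $W$, extended by zero below $\Gamma$, is admissible, and that (a) or (b) holds in $\mathcal C_{s+\ell_j}$ with $K=K_j$, $h=h_j$. Then
\begin{equation}\label{dec}
\sup_{\mathcal C_s}W\le e^{-6K_j}\sup_{\mathcal C_{s+\ell_j}}W .
\end{equation}
Indeed, let $X\in\mathcal C_s$. If $H(X)\ge h_j$ then $W(X)=0$. Otherwise $\Omega\cap Q_{\ell_j}(X)\subset\mathcal C_{s+\ell_j}$, because $J$ is large, and we apply Lemma \ref{ML} six times.

\begin{lem}[Carleson estimate]\label{CE}
We have $u\le e^{4K_J}$ in $\mathcal C_{3/5}$.
\end{lem}

\begin{proof}
Suppose that $u\le e^{8K_j}$ in $\mathcal C_{s+\ell_j}$. By \eqref{int}, the functions $W=(u-e^{2K_j})^+$ and $f=e^{-K_j}u$ satisfy (b). Hence \eqref{dec} gives
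$$u\le2e^{2K_j}\le e^{8K_{j-1}}\quad\text{in }\mathcal C_s .$$
Since $u$ is bounded in $\mathcal C_{2/3}$, we can start from some large $j$ and descend to $j=J$.
\end{proof}

\begin{proof}[Proof of \eqref{PBH}]
Let $U=e^{-7K_J}u$. Put $a_J=0$, $s_J=3/5$, and
$$a_{j+1}=a_j+e^{-K_j},\qquad s_{j+1}=s_j-\ell_j>1/2 .$$
We claim that $U\le a_jv+e^{-3K_j}$ in $\mathcal C_{s_j}$. For $j=J$ this is Lemma \ref{CE}. Assume it for $j$, and let
$$W=(U-a_{j+1}v)^+\le e^{-3K_j},\qquad f=e^{2K_j}v .$$
Where $W>0$ we have $e^{-K_j}v<U-a_jv\le e^{-3K_j}$, that is $f<1$. Together with \eqref{int} this gives (a). By \eqref{dec}, $W\le e^{-3K_{j+1}}$ in $\mathcal C_{s_{j+1}}$, which is the claim for $j+1$. The sequence $a_j$ is bounded by $1$, so $U\le v$ in $\mathcal C_{1/2}$.
\end{proof}

\begin{rem}
In the definitions of $W$ one may replace $u$ by any nonnegative subsolution below $u$ that vanishes continuously on $\Gamma$. So \eqref{PBH} also holds when $u$ is an increasing limit of such subsolutions, which is the convention of \cite{DS3} at irregular boundary points.
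\end{rem}

We make two reductions in Lemma \ref{ML}. It suffices to prove $W(X_0)\le e^{-cK}$ when $W\le1$, for a universal $c>0$, since this can be iterated at the cost of enlarging $C_*$. Next, replacing $W$ by $(W-\delta)^+$ and letting $\delta\to0$, we may assume that $W=w^+$ near $\operatorname{supp}W\subset\Omega$, where $w$ is a subsolution in a neighborhood of $\operatorname{supp}W$.

\section{Divergence form and the proof of Theorem \ref{T1}}

Here we prove Lemma \ref{ML} for $L=\dv(A\nabla\,\cdot)$. No regularity of $g$ is used, so by translation and scaling we take $X_0=0$ and $h=1$. We work in $Q_{R+2}$, where $R\ge2$ is a universal constant chosen below.

Replace $f$ by $f+1$. Let $(\sigma_0,\sigma_1)=(1,0)$ in case (a), and $(\sigma_0,\sigma_1)=(0,1)$ in case (b). Then $f\ge1$, and
\begin{equation}\label{ends}
f(X+\sigma_0e_n)\ge e^K,\qquad f(X+\sigma_1e_n)\le2\qquad\text{if }X\in Q_R,\ W(X)>0 .
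\end{equation}
Fix $t_1\in(-1,0]$ and $T\in(0,1]$. Let $\sigma(t)$ be affine, with $\sigma(t_1-T)=\sigma_0$ and $\sigma(t_1)=\sigma_1$. For $t\in[t_1-T,t_1]$ define
$$b(x,t):=f(x+\sigma(t)e_n,t)^{-\theta}\le1,\qquad\theta:=\frac{\lambda^2}{8\Lambda^2}.$$
Since $\Omega$ is invariant under upward translations, $b$ is defined near the support of $W$. With $\tilde A(x,t)=A(x+\sigma(t)e_n,t)$, the chain rule gives, in the weak sense,
$$(W^2)_t\le\dv(A\nabla W^2)-2\lambda|\nabla W|^2,\qquad
b_t\le\dv(\tilde A\nabla b)-\frac\lambda\theta\frac{|\nabla b|^2}{b}+\sigma'\,\partial_nb .$$
Let
$$\eta(x):=(e^{-|x|/T}-e^{-R/T})^+,\qquad I(t):=\int W^2b\,\eta^2\,dx .$$
We multiply the first inequality by $b\eta^2$ and the second by $W^2\eta^2$, and add. This is justified by mollifying both inequalities in $(x,t)$, since $W^2$ and $b$ are nonnegative and bounded, with gradients in $L^2_{loc}$. In terms of
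$$p_1=\sqrt b\,\eta|\nabla W|,\quad p_2=\frac{W\eta|\nabla b|}{\sqrt b},\quad p_3=\sqrt b\,W|\nabla\eta|,\quad p_4=\frac{\sqrt b\,W\eta}{T},$$
we obtain, in the sense of distributions,
$$I'\le\int\Big(-2\lambda p_1^2-\frac\lambda\theta p_2^2+\Lambda(4p_1p_2+4p_1p_3+2p_2p_3)+p_2p_4\Big)dx .$$
By the choice of $\theta$ we have $4\Lambda p_1p_2\le\lambda p_1^2+\frac{\lambda}{2\theta}p_2^2$. So the integrand is at most $C(p_3^2+p_4^2)$. Moreover $|\nabla\eta|\le T^{-1}(\eta+e^{-R/T})\chi_{B_R}$, and hence
$$I'\le C_1T^{-2}\big(I+|B_R|e^{-2R/T}\big),\qquad C_1=C_1(\lambda,\Lambda).$$

By \eqref{ends}, $I(t_1-T)\le|B_R|e^{-\theta K}$, while $b\ge1/2$ on $\{W>0\}$ at time $t_1$. Also $\eta\ge\frac12e^{-1/T}$ in $B_1$. Gronwall's inequality therefore gives
$$\int_{B_1}W^2(x,t_1)\,dx\le8|B_R|\,e^{(C_1+2)/T}\big(e^{-\theta K}+e^{-2R/T}\big).$$
Choose $R=C_1+2$ and $T=2R/(\theta K)$, which is at most $1$ for large $K$. The right side is then $16|B_R|e^{-\theta K/2}$, for every $t_1\in(-1,0]$. The local bound for subsolutions \cite{M} yields
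$$W(0)\le C\|W\|_{L^2(Q_1)}\le Ce^{-\theta K/4}.$$
This proves Lemma \ref{ML}, and with it Theorem \ref{T1}. \qed

\section{Non-divergence form and the proof of Theorem \ref{T2}}

Here we prove Lemma \ref{ML} for $L=\tr(AD^2\,\cdot)$, working in $Q_{20h}(X_0)$. In this section $c$ and $C$ depend only on $n,\lambda,\Lambda$, and $o(1)$ refers to $K\to\infty$, uniformly in $W,f,h,X_0$ and the starting points and times below. The constant $M$ affects only how large $K$ must be. A small $\eps=\eps(n,\lambda,\Lambda)\in(0,1/10)$ will be fixed in Step 2, and we set
$$1/\alpha_0:=2+\eps/2 .$$
We have $|H(x,t)-H(y,t)|\le(M+1)|x-y|^{\alpha_0}$ for $|x-y|\le1$. So there is $c_M>0$ such that, if $\sigma\le2$ and $r\le c_M\sigma^{1/\alpha_0}$, then
\begin{align}
(x,t)\in\Omega\quad&\Longrightarrow\quad\overline B_{4r}(x+\sigma e_n)\times\{t\}\subset\Omega,\label{G1}\\
(x+\sigma e_n,t)\notin\Omega\quad&\Longrightarrow\quad(B_r(x)\times\{t\})\cap\Omega=\emptyset .\label{G2}
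\end{align}

The plan is to carry bounds for $f$ along lifted copies of a diffusion path. This forces a path that stays in $\{W>0\}$ to spend most of its time in a thin set, which is unlikely.

\subsection{Following a path}
Let $\tilde A$ be a mollification of $A$ and $\tilde L=\tr(\tilde AD^2\,\cdot)$. No constant will depend on the mollification. For $Y=(y,t_Y)$, let $\PP_Y$ be the law of the Markov process
$$\gamma(s)=(\xi_s,t_Y-s),\qquad d\xi_s=\big(2\tilde A(\gamma(s))\big)^{1/2}dB_s,\qquad\xi_0=y,$$
with filtration $\mathcal F_s$. We use the exponential martingale bound and Krylov's estimate \cite[Chapter 2]{Kr}:
\begin{gather}
\PP_Y\Big(\sup_{s\le T}|\xi_s-\xi_0|\ge r\Big)\le Ce^{-cr^2/T},\label{F1}\\
\EE_Y\int_0^{\tau_r}|F(\gamma(s))|\,ds\le Cr^{\frac n{n+1}}\|F\|_{L^{n+1}(Q_r(Y))},\label{F2}
\end{gather}
where $\tau_r$ is the exit time from $Q_r(Y)$. The next lemma uses a standard barrier from the Krylov--Safonov theory.

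\begin{lem}\label{tube}
Let $y(t)\in\R^n$ and $r(t)>0$ be Lipschitz on $[t_1,t_2]$. Let $\phi\ge0$ be continuous on the tube $\{|x-y(t)|\le r(t)\}$, and a solution for $L$ or $\tilde L$ inside it. Then
$$\inf_{B_{r(t_2)/2}(y(t_2))}\phi(\cdot,t_2)\ge\frac12\exp\Big(-C\int_{t_1}^{t_2}\big(|\dot y|^2+\dot r^2+r^{-2}\big)dt\Big)\inf_{B_{r(t_1)}(y(t_1))}\phi(\cdot,t_1).$$
\end{lem}

\begin{proof}
Let $z=(x-y)/r$, $q=1-|z|^2$ and $\psi=q^2$. For either operator,
$$L\psi\ge\frac{8\lambda|z|^2-4n\Lambda q}{r^2},\qquad|\psi_t|\le\frac{4\lambda|z|^2}{r^2}+\frac{q^2}\lambda(|\dot y|+|\dot r|)^2 .$$
Since $4n\Lambda q-4\lambda(1-q)\le Cq^2$, we get $\psi_t-L\psi\le C(|\dot y|^2+\dot r^2+r^{-2})\psi$. Now compare $\phi$ with a multiple of $\psi\exp\big(-C\int_{t_1}^t(|\dot y|^2+\dot r^2+r^{-2})\big)$.
\end{proof}

Apply this to the solution for $\tilde L$ with initial datum $\chi_{B_\rho(z)}$, taking $y$ affine and $r^2=\rho^2/4+t-t_1$. For $\rho\le R$ and $\kappa\ge1$ we find
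\begin{equation}\label{hit}
\PP_Y(\xi_s\in B_\rho(z))\ge c\,(\rho/R)^Ce^{-C\kappa^2}\qquad\text{if }R^2\le s\le2R^2,\ |z-\xi_0|\le5\kappa R .
\end{equation}

For an interval $I=[s,s+T]$, define the energy of the path at scale $r$ by
$$\mathcal E_r(I):=\inf\Big\{\int_I|\dot y|^2:\ y\text{ Lipschitz},\ |y-\xi|<r\text{ on }I\Big\}.$$

\begin{lem}\label{energy}
We have $\EE_Y\big[e^{c\,\mathcal E_r(I)}\,|\,\mathcal F_s\big]\le e^{CT/r^2}$. Consequently, for some $C_2=C_2(n,\lambda,\Lambda)$,
$$\EE_Y\,\mathcal E_r(I)\le CT/r^2,\qquad\EE_Y\big(\mathcal E_r(I)-C_2T/r^2\big)^+\le C .$$
\end{lem}

\begin{proof}
We may take $s=0$. Let $p=12n\Lambda$, $q=1-|z|^2/r^2$ and $\zeta(z)=-p\log q$. Then $|\nabla\zeta|^2=4p^2(1-q)/(rq)^2$ and $|D^2\zeta|\le6p/(rq)^2$. Considering $q\le1/2$ and $q>1/2$ separately, we get
$$\tr(\tilde AD^2\zeta)\le\tfrac14|\nabla\zeta|^2+C/r^2 .$$
Solve $\dot y=\nabla\zeta(\xi-y)$, $y(0)=\xi_0$, for as long as $|\xi-y|<r$, and let $\mathcal D=\int|\dot y|^2$. By It\^o's formula, up to time $T$,
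$$\zeta(\xi-y)+\tfrac34\mathcal D\le CT/r^2+\mathcal N,$$
where $\mathcal N$ is a local martingale with $\langle\mathcal N\rangle\le2\Lambda\mathcal D$. With $a=1/(4\Lambda)$ this gives
$$a\big(\zeta(\xi-y)+\tfrac12\mathcal D\big)\le CT/r^2+a\mathcal N-\tfrac12a^2\langle\mathcal N\rangle .$$
So the exponential of the left side has expectation at most $e^{CT/r^2}$, at time $T$ stopped when $\zeta$ first reaches any given level. Letting the level tend to infinity, we see that $|\xi-y|<r$ on $I$ almost surely, and we obtain the first estimate. The other two follow from Jensen's inequality and from $x^+\le e^{cx}/c$.
\end{proof}

Let $D:=\{W>0\}\cap Q_{10h}(X_0)$, and let $\tau$ be the exit time of $\gamma$ from $D$. Set
$$r_0:=K^{-3},\qquad\sigma_*:=K^{-1-\eps},\qquad\mu(X,\sigma):=\log\inf_{B_{r_0}(x+\sigma e_n)}f(\cdot,t).$$
By \eqref{G1}, $\mu$ is defined for $X\in D$ and $\sigma_*\le\sigma\le2h$. The next lemma is deterministic.

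\begin{lem}\label{lift}
Let $I=[s,s+T]\subset[0,\tau)$, $r_0\le r\le\min(h,\sqrt T)$, and $\sigma,\sigma'\in[\sigma_*,2h]$. Assume that for some $\underline\sigma\le\min(\sigma,\sigma')$,
\begin{equation}\label{room}
\overline B_{4r}(\xi_{s'}+\underline\sigma e_n)\times\{t_Y-s'\}\subset\Omega\qquad\text{for all }s'\in I .
\end{equation}
Then
$$\mu(\gamma(s),\sigma)\ge\mu(\gamma(s+T),\sigma')-C\Big(\mathcal E_r(I)+\frac T{r^2}+\frac{|\sigma-\sigma'|^2}T+\log K\Big).$$
\end{lem}

\begin{proof}
Take a nearly optimal curve for $\mathcal E_r(I)$, and add an affine function so that it agrees with $\xi$ at both ends of $I$. It then stays within $2r$ of $\xi$. Add also the affine lift which equals $\sigma e_n$ at $s$ and $\sigma'e_n$ at $s+T$. Apply Lemma \ref{tube} to this curve, as a function of $t=t_Y-s'$, with radius
$$\min\big\{r_0^2+4(t-t_1),\,4r^2\big\}^{1/2},\qquad t_1=t_Y-s-T .$$
The radius starts at $r_0$ and ends at $2r$, and it contributes at most $C(\log K+T/r^2)$ to the integral. The tube lies in $\Omega\cap Q_{20h}(X_0)$ by \eqref{room} and the upward invariance of $\Omega$.
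\end{proof}

We call the subtracted term the \emph{loss} on $I$.

\subsection{Proof of Lemma \ref{ML}}
We may assume $X_0\in D$.

\smallskip\noindent
\emph{Step 1: lifts between $2h$ and $K^{-1+\eps}$.}
Let $\sigma_j=2^{1-j}h$, and let $J$ now denote the last index with $\sigma_J\ge K^{-1+\eps}$. Thus $1\le J\le C\log K$. Define
$$G:=\begin{cases}\{X\in D:\ \mu(X,\sigma_J)\ge3K/4\}&\text{in case (a)},\\ \{X\in D:\ \mu(X,\sigma_J)\le K/4\}&\text{in case (b)}.\end{cases}$$
We claim that there is $T'\le Ch^2/K$ such that
\begin{equation}\label{S1}
\PP_{X_0}\big(\tau>s+T',\ \gamma(s)\notin G\big)\le e^{-cK}\qquad\text{for all }s\ge T'.
\end{equation}

For $1\le j\le J$ and a small constant $\eta>0$, put
$$N_j=\eta K/j^2,\qquad r_j=\sigma_j/N_j,\qquad T_j=N_jr_j^2,\qquad T'=\textstyle\sum T_j .$$
Then $T'\le Ch^2/(\eta K)$, and $r_0\le r_j\le\min(h,\sqrt{T_j})$ for large $K$. Also
$$r_j\sigma_j^{-1/\alpha_0}\le K^{(1-\eps)(1+\eps/2)}/N_j=o(1).$$
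By \eqref{G1}, condition \eqref{room} holds with $r=r_j$ and $\underline\sigma=\sigma_j$. So we can pass between the lifts $\sigma_{j-1}$ and $\sigma_j$, in either direction, over any interval $I_j\subset[0,\tau)$ of length $T_j$. The loss is at most $C(\mathcal E_{r_j}(I_j)+N_j+\log K)$.

In case (a), divide $[s,s+T']$ into consecutive intervals $I_J,\dots,I_1$. In case (b), divide $[s-T',s]$ into consecutive intervals $I_1,\dots,I_J$. On $D$ we have $\mu(\cdot,\sigma_0)\ge K$ in case (a), and $\mu(\cdot,\sigma_0)\le0$ in case (b). Hence, on $\{\tau>s+T'\}$, we have $\gamma(s)\in G$ unless the total loss exceeds $K/4$. That loss is at most
$$C\Big(\sum_j\mathcal E_{r_j}(I_j)+\eta K+\log^2K\Big).$$
Lemma \ref{energy} gives $\EE\exp\big(c\sum\mathcal E_{r_j}(I_j)\big)\le e^{C\eta K}$. Fixing $\eta$ small, we obtain \eqref{S1} from Chebyshev's inequality.

\smallskip\noindent
\emph{Step 2: lifts between $K^{-1+\eps}$ and $K^{-1-\eps}$.}
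Set
$$\rho=K^{-2-3\eps},\qquad R=K^{-2+2\eps},\qquad N=\lceil K^{1-\eps}\rceil,\qquad T''=NR^2 .$$
Since $\rho\,\sigma_*^{-1/\alpha_0}=o(1)$, both \eqref{G1} and \eqref{G2} hold with $r=\rho$ and $\sigma\in[\sigma_*,2]$. Let $m=m(n,\lambda,\Lambda)$ be an integer to be fixed in Step 3. Define
\begin{align*}
P&:=(\sigma_*e_n,0),&s^*&:=s+T''&&\text{in case (a)},\\
P&:=(\sigma_*e_n,-r_0^2),&s^*&:=s-T''&&\text{in case (b)},
\end{align*}
and
$$S:=\{X\in D:\ W(X+iP)=0\text{ for }i=1,\dots,m\}.$$
We claim that for all $Y\in D$ and $s\ge2T''$,
\begin{equation}\label{S2}
\PP_Y\big(\tau>s+T'',\ \gamma(s^*)\in G,\ \gamma(s)\notin S\big)=o(1).
\end{equation}

Divide the interval between $s$ and $s^*$ into $N$ intervals $I_k=[s_k,s_k+R^2]$. Call $I_k$ \emph{bad} if \eqref{room} fails on it for $r=R$, $\underline\sigma=\sigma_*$, and let $N_{\rm bad}$ be the number of bad intervals. For $1\le i\le m$, we pass between the lift $\sigma_J$ at time $s^*$ and the lift $i\sigma_*$ at time $s$ in $N$ equal steps, each of size at most $2R$. We use Lemma \ref{lift} with $r=\rho$ on the bad intervals and with $r=R$ on the others. Since $R^2/\rho^2=K^{10\eps}$, on $\{\tau>s+T''\}$ the total loss is, for every $i$, at most
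$$\mathcal L:=C\sum_k\Big(\mathcal E_R(I_k)+\big(\mathcal E_\rho(I_k)-C_2K^{10\eps}\big)^++\log K\Big)+CK^{10\eps}N_{\rm bad}.$$

We now show that a surviving path has few bad intervals. By \eqref{F1} we can choose $\kappa^2=C\eps\log K$ so that the path moves by $\kappa R$ during $[s_k-R^2,s_k+R^2]$ with probability at most $CK^{-11\eps}$. Let $\mathcal B_k\in\mathcal F_{s_k-R^2}$ be the event that $\tau>s_k-R^2$ and
$$(B_\rho(z)\times\{t_Y-s'\})\cap\Omega=\emptyset\quad\text{for some }s'\in I_k,\ \ |z-\xi_{s_k-R^2}|\le5\kappa R .$$
If $\tau>s+T''$ and $I_k$ is bad, then by \eqref{G2} either $\mathcal B_k$ occurs or the path moves by $\kappa R$ as above. On $\mathcal B_k$, \eqref{hit} shows that the conditional probability of $\tau\le s_k+R^2$ is at least $cK^{-C\eps}$. Therefore
$$cK^{-C\eps}\sum_k\PP_Y(\mathcal B_k)\le\sum_k\PP_Y\big(s_k-R^2<\tau\le s_k+R^2\big)\le2 .$$
Combining this with Lemma \ref{energy},
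$$\EE_Y[\mathcal L;\ \tau>s+T'']\le CN\log K+CK^{10\eps}\big(NK^{-11\eps}+K^{C\eps}\big).$$
The constant in the last exponent depends only on $n,\lambda,\Lambda$. We fix $\eps$ so small that the right side is $o(K)$. Then $\PP_Y(\mathcal L>K/4,\ \tau>s+T'')=o(1)$.

Suppose that $\tau>s+T''$, $\gamma(s^*)\in G$ and $\mathcal L\le K/4$, and let $1\le i\le m$.

In case (a) we get $\mu(\gamma(s),i\sigma_*)\ge K/2$. So $f(\gamma(s)+iP)>1$, and $W(\gamma(s)+iP)=0$.

In case (b) we get $\mu(\gamma(s),i\sigma_*)\le K/2$. By \eqref{F1}, outside an event of probability $o(1)$ the path moves less than $\rho$ during $[s,s+4mr_0^2]$. Then $Q_{2\sqrt m\,r_0}(\gamma(s)+i\sigma_*e_n)\subset\Omega$ by \eqref{G1}, and Theorem \ref{Har} gives
$$f(\gamma(s)+iP)\le C(m)e^{K/2}<e^K .$$
Again $W(\gamma(s)+iP)=0$. In both cases $\gamma(s)\in S$, and \eqref{S2} follows.

\smallskip\noindent
\emph{Step 3: the set $S$ is thin.}
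Since $W>0$ on $S$, the sets $S+iP$, $0\le i\le m$, are pairwise disjoint. Let $d=m\sigma_*$ and $\ell\ge1$. The translates $Q_{\ell d}(Y)+iP$ all lie in $Q_{3\ell d}(Y)$, so
$$|S\cap Q_{\ell d}(Y)|\le C|Q_{\ell d}|/m .$$
By \eqref{F1} and \eqref{F2}, choosing first $\ell$ and then $m$ large,
\begin{equation}\label{S3}
\EE_Y\int_0^{d^2}\chi_S(\gamma(s))\,ds\le Cd^2\big(e^{-c\ell^2}+\ell^2m^{-\frac1{n+1}}\big)\le\frac{d^2}{20}.
\end{equation}

Note that $T''=o(d^2)$. Let $Z$ be the time that $\gamma$ spends outside $G$ during $[0,d^2]$. On $\{\tau>d^2\}$, every $s\in[2T'',d^2-T'']$ satisfies one of three alternatives: $\gamma(s^*)\notin G$, or $\gamma(s)\in S$, or the event in \eqref{S2}. If $Z\le d^2/2$, the last two occupy a set of times of measure at least $d^2/3$. By \eqref{S2}, \eqref{S3} and Fubini's theorem, the expected measure of that set is at most $d^2/10$. Hence
\begin{equation}\label{block}
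\PP_Y\big(\tau>d^2,\ Z\le d^2/2\big)\le3/10<e^{-1}\qquad\text{for all }Y\in D .
\end{equation}

Now start at $X_0$ and consider $k=\lceil K\rceil$ consecutive blocks of length $d^2$, beginning at time $T'$. Let $T_*=2T'+kd^2$. Since $h\ge K^{-\eps}$, we have $T_*\le Ch^2/K$. By \eqref{block} and the Markov property, the probability that $\tau>T_*$ and $\gamma$ spends at most $d^2/2$ outside $G$ in every block is at most $e^{-K}$. By \eqref{S1} and Fubini's theorem, the probability that $\tau>T_*$ and this fails in some block is at most $2ke^{-cK}$. With \eqref{F1}, and a smaller $c$, we conclude that
\begin{align*}
\PP_{X_0}\big(\gamma(\tau)\notin Q_{10h}(X_0)\big)&\le\PP_{X_0}(\tau>T_*)+\PP_{X_0}\Big(\sup_{s\le T_*}|\xi_s-\xi_0|\ge10h\Big)\\
&\le e^{-cK}.
\end{align*}

Finally, $W=w$ on $\overline D$, where $w\in W^{2,1}_{n+1}$ is a subsolution near $\overline D$. Also $W(\gamma(\tau))=0$ if $\gamma(\tau)\in Q_{10h}(X_0)$. It\^o's formula for $W^{2,1}_{n+1}$ functions \cite[Chapter 2]{Kr} and \eqref{F2} give
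$$W(X_0)\le e^{-cK}+C\|(L-\tilde L)w\|_{L^{n+1}(D)}.$$
The last term tends to $0$ as $\tilde A\to A$ almost everywhere. This proves Lemma \ref{ML}, and with it Theorem \ref{T2}. \qed

\section{Proof of Theorem \ref{T3}}

The domain is a half-space in which low walls appear for very short times, each with one narrow gap. Passing through all the gaps carries a Brownian path out through the side of $\mathcal C_1$, and this is much more likely than climbing over a wall.

\subsection{The domain}
For $j\ge1$ let $T_j=4^{-j}$ and $d_j=\omega(T_j^8)$. Since $\omega$ is not Dini, $\sum d_j=\infty$. Let $\mathcal J$ be the set of $j$ such that $2^{j/2}d_j\ge2^{i/2}d_i$ for all $i\le j$. For any $j$, if $i$ is the largest element of $\mathcal J$ not exceeding $j$, then $d_j\le2^{(i-j)/2}d_i$. Hence $\sum_{j\in\mathcal J}d_j=\infty$. For $j\in\mathcal J$ and $i\le j$ we have $d_i^2/T_i\le2^{i-j}d_j^2/T_j$, so
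\begin{equation}\label{rec}
\sum_{i\le j}\frac{d_i^2}{T_i}\le\frac{2d_j^2}{T_j},\qquad\frac{d_j^2}{T_j}\ge c\,2^j\qquad(j\in\mathcal J).
\end{equation}

Choose finite sets $\mathcal J_k\subset\mathcal J\cap\{j:d_j\le1\}$ with $\max\mathcal J_k<\min\mathcal J_{k+1}$ and $\sum_{j\in\mathcal J_k}d_j\ge4$. Let $a_k=\min\mathcal J_k$ and $t_k=4T_{a_k}$. For $j\in\mathcal J_k$ put
$$z_j=\frac12\sum_{i\in\mathcal J_k,\ i\ge j}d_i,$$
$$g_j(x',t)=d_j\Big(1-\frac{|t-t_k+T_j|}{T_j^8}\Big)^+\min\Big\{1,\frac{(|x_1-z_j|-T_j^2)^+}{T_j^8}\Big\}.$$
Between two points at distance $r=|x'-y'|+|t-s|$, the function $g_j$ varies by at most $d_j\min(1,r/T_j^8)$. This is at most $\omega(r)$, by concavity. The $g_j$ have disjoint supports, so $g:=\sum g_j=\sup g_j$ satisfies \eqref{mod}. Also $g\ge0$ and $g(\cdot,0)=0$.

Let $\xi=(\xi^1,\dots,\xi^n)$ be Brownian motion with generator $\Delta$, started at $x$, and consider the path $(\xi_s,t-s)$. Let $u(x,t)$ be the probability that it leaves $\mathcal C_1$ at a point not on $\Gamma$. Let $v(x,t)$ be the probability that it leaves through the top $\{H=1\}$. Both are bounded positive caloric functions. They vanish continuously on $\Gamma$: for $t\ne0$ the graph is locally Lipschitz, and at $t=0$ we compare with the half-space $\{x_n>0\}\supset\Omega$.

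\subsection{The quotient is unbounded}
Fix $k$ large. All indices below belong to $\mathcal J_k$. Start the path at $X_k=(ye_n,t_k)\in\mathcal C_{1/2}$, where $y=\min_jT_j$. It meets the walls at times $s=T_j$, in decreasing order of $j$. Let $\delta_j\in[\frac34T_j,T_j]$ be the time elapsed at wall $j$ since the previous wall, or since the start. Put
$$F_j^\pm=\{|\xi^1_{T_j}-z_j|\le T_j^2\pm T_j^3\},\qquad q_j=\frac{2T_j^2}{\sqrt{4\pi\delta_j}}\,e^{-d_j^2/(16\delta_j)} .$$
The displacement from any point of the previous gap to any point of gap $j$ is $d_j/2+O(T_j^2)$. So the conditional probability of $F_j^\pm$, given any such starting point, is $q_j(1+O(T_j))$. Since $\sum T_j<\infty$,
\begin{equation}\label{prod}
\PP\Big(\bigcap_{i>j}F_i^+\Big)\le C\prod_{i>j}q_i,\qquad\PP\Big(\bigcap_iF_i^-\Big)\ge c\prod_iq_i .
\end{equation}

\emph{Lower bound for $u$.} Condition on values of $\xi^1$ at the times $T_j$ for which all $F_j^-$ hold. Near $T_j$ the path $\xi^1$ consists of Brownian bridges (or a free motion) with drift $O(1/T_j)$. So it moves by more than $T_j^3$ during $[T_j-T_j^8,T_j+T_j^8]$ with probability at most $Ce^{-c/T_j^2}$. With conditional probability at least $1/2$ this happens for no $j$, and then $g=0$ along the path up to time $T_{a_k}$. Independently, $\xi^n$ stays positive up to that time with probability at least $cy$. Since $z_{a_k}\ge2$, such a path leaves $\mathcal C_1$ without touching $\Gamma$. Thus
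$$u(X_k)\ge cy\prod_iq_i .$$

\emph{Upper bound for $v$.} Suppose the path leaves through the top. Let $j$ be the largest index such that $F_j^+$ fails or the path has left $\mathcal C_1$ by time $T_j$. It exists because $z_{a_k}\ge2$. Then $F_i^+$ holds for all $i>j$, and $\xi^n$ reaches $d_j$ by time $T_j$ without first hitting $0$. Optional stopping for the martingale $e^{-\nu^2s}\sinh(\nu\xi^n_s)$, with $\nu=d_j/(2T_j)$, bounds the probability of the latter event by
$$e^{\nu^2T_j}\frac{\sinh(\nu y)}{\sinh(\nu d_j)}\le\frac{Cy}{T_j}\,e^{-d_j^2/(4T_j)} .$$
By independence and \eqref{prod},
$$v(X_k)\le Cy\sum_jT_j^{-1}e^{-d_j^2/(4T_j)}\prod_{i>j}q_i .$$

We have $\log(1/q_i)\le d_i^2/(12T_i)+Ci$. So \eqref{rec} gives $\prod_{i\le j}q_i^{-1}\le\exp\big(d_j^2/(6T_j)+Cj^2\big)$, and therefore
$$\frac{v(X_k)}{u(X_k)}\le C\sum_{j\in\mathcal J_k}\exp\Big(Cj^2-\frac{d_j^2}{12T_j}\Big)\le C\sum_{j\in\mathcal J_k}e^{Cj^2-c2^j}.$$
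The right side tends to $0$ as $k\to\infty$. \qed

\end{document}
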